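\documentclass[12pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\1}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Mixing for a nonlinear oscillator attached to an infinite harmonic chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We consider Rubin's model: a classical particle of mass $M$ moves in a confining potential $U$ and is tied to the end of an infinite chain of unit masses and unit springs. We prove that the Hamiltonian flow is mixing at every temperature if $U$ is sufficiently regular and its Hessian is bounded above by a constant smaller than $4M-2$. This threshold is optimal. The anharmonicity need not be small, and arbitrarily deep double wells are allowed. The chain has a bounded frequency band, so its random force is determined by its own past and the known ergodic theorems for heat baths do not apply. We construct instead an anticipating asymptotic coupling, based on an explicit density for the trajectories of the particle.
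\end{abstract}

\section{Introduction}

Let $d\ge1$, $M>0$ and $U:\R^d\to\R$. Our subject is the long time behaviour of the infinite Hamiltonian system
\begin{equation}\label{chain}
M\ddot q_0=q_1-q_0-\nabla U(q_0),\qquad \ddot q_n=q_{n+1}-2q_n+q_{n-1},\quad n\ge1,
\end{equation}
where $q_n\in\R^d$. This is Rubin's model \cite{Ru60} of a particle in a heat bath. It also describes $d$ scalar particles, each tied to its own chain, which interact through $U$. In the variables $q=q_0$, $v=y_0=\dot q_0$, $y_{2n-1}=q_n-q_{n-1}$ and $y_{2n}=\dot q_n$, it reads
\begin{equation}\label{first}
\dot q=v,\qquad M\dot v=y_1-\nabla U(q),\qquad \dot y_n=y_{n+1}-y_{n-1},\quad n\ge1.
\end{equation}
Fix an inverse temperature $\beta>0$. We assume throughout:
\begin{itemize}
\item[(A)] $U\in\mathrm C^4$, its derivatives of orders two, three and four are bounded, and $\int(1+|q|^2)\ee^{-\beta U(q)}\dd q<\infty$.
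\end{itemize}
The vector field in \eqref{first} is then globally Lipschitz on the Hilbert space defined by $\sum_{n\ge1} n^{-2}|y_n|^2<\infty$, so it generates a flow $\Phi_t$. Let $\mu$ be the Gibbs measure, under which $q,v,y_1,y_2,\dots$ are independent with densities proportional to $\ee^{-\beta U(q)}$, $\ee^{-\beta M|v|^2/2}$ and $\ee^{-\beta|y_n|^2/2}$. Approximation by finite chains shows that $\Phi_t$ preserves $\mu$ (cf.\ \cite{LLL77}). The question is whether the chain really acts as a heat bath, that is, whether $(\Phi_t,\mu)$ is ergodic and mixing.

For quadratic $U$ the system is Gaussian and the answer is classical \cite{Ru60,FKM65,CM71,LL75}. For nonlinear forces, Jak\v si\'c and Pillet \cite{JP98} proved mixing for reservoirs which are coupled to the particle at almost every frequency; see also \cite{EPR99}. A lattice is not such a reservoir. The random force exerted by our chain has spectrum in $[-2,2]$. It is an entire function of time, so any piece of its past determines its whole future, and there is no fresh noise on which a Markov or Girsanov argument could be based. The results we know for lattice reservoirs at positive temperature require a small anharmonicity, as in the work of Fidaleo and Liverani \cite{FL99} on the quantum chain. Our main result needs no smallness.

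\begin{theorem}\label{main}
Assume (A), and suppose that there is a number $\kappa<4M-2$ with $D^2U(q)\le\kappa\,\mathrm{Id}$ for all $q$. Then, for all $F_1,F_2\in\mathrm L^2(\mu)$,
$$
\lim_{t\to\infty}\int (F_1\circ\Phi_t)\,F_2\,\dd\mu=\int F_1\,\dd\mu\int F_2\,\dd\mu .
$$
\end{theorem}

In particular, every initial law which is absolutely continuous with respect to $\mu$ returns to equilibrium. Every potential satisfying (A) is covered once the particle is heavy enough. For $M=d=1$ one may take $U(q)=q^2/2-b\log\cosh q$ with any $b>0$.

The threshold cannot be raised. Let $U(q)=\kappa q^2/2$ with $\kappa>\max(0,4M-2)$. There is a $\lambda\in(0,1)$ with $\kappa=M\omega^2-1-\lambda$, where $\omega^2=2+\lambda+1/\lambda$. Then $q_n(t)=(-\lambda)^n\cos\omega t$ is a square summable normal mode, and its energy is a nonconstant conserved quantity. We do not settle the case of anharmonic potentials whose curvature reaches or exceeds $4M-2$, such as $U(q)=q^4$.

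The theorem also applies to a particle of mass $M$ at the origin of a chain indexed by $\Z$. The even part of that system solves \eqref{chain} with $M/2$ and $U/2$. The odd part is an independent harmonic chain with a fixed end, which is mixing. Hence the two-sided system is mixing if $\kappa<4(M-1)$.

The proof is an asymptotic coupling in the sense of \cite{HMS11}. From two trajectories we build a third which follows the first in the remote past and the second in the remote future, and whose law is absolutely continuous with respect to the true one. To do so we label trajectories, in effect, by their own low frequency part instead of by the force which drives them. The curvature bound makes the high frequencies a stable function of the low ones, as in the reduction of Amann and Zehnder \cite{AZ80}, even if the initial value problem is unstable. The new labels have an explicit density of Gibbs type. We exchange two sequences of labels on a half-line and show that the energy cost is bounded in probability. This is the principle behind uniqueness of one-dimensional Gibbs states \cite{BLP79}. Here the interaction decays too slowly for a bound by absolute values, and we have to exploit cancellations.

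The density will come from the Gaussian change of variables formula (\cite[Chapter II]{K75}; see also \cite{Ra74}). Write $\br t:=1+|t|$. Let $E$ and $E^*$ be the spaces of sequences $(\psi_n)_{n\in\Z}$ in $\R^d$ with $\sum\br n^{-2}|\psi_n|^2<\infty$ and $\sum\br n^{2}|\psi_n|^2<\infty$, respectively. Let $\gamma$ be the law on $E$ of independent standard Gaussian vectors.

\begin{proposition}\label{kuo}
Let $u:E\to E^*$ be continuously Fr\'echet differentiable, and assume that $\psi\mapsto\psi+u(\psi)$ is a diffeomorphism of $E$. Then the image of $\gamma$ under its inverse has the density
$$
|\det(1+Du(\psi))|\,\exp\big\{-(\psi,u(\psi))-\tfrac12\|u(\psi)\|_2^2\big\}
$$
with respect to $\gamma$, where $\det$ is the Fredholm determinant on $\ell^2$.
\end{proposition}

We use the standard properties of Fredholm determinants \cite{Si05} without comment.

\section{The memory of the chain}

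Replacing $U$ by $\beta U(\cdot/\sqrt\beta)$ and rescaling, we may assume $\beta=1$. A concave $U$ violates (A), so $\kappa>0$ and $M>1/2$. Put
$$
W(q):=U(q)-\tfrac\kappa2|q|^2,\qquad\text{so that}\qquad -c_W\,\mathrm{Id}\le D^2W\le0
$$
for some $c_W<\infty$. In the coordinates $x=(x_{-1},x_0,x_1,\dots)=(\sqrt\kappa\,q,\sqrt M\,v,y_1,\dots)$, equation \eqref{first} becomes
\begin{equation}\label{xeq}
\dot x=Jx-M^{-1/2}e_0\,\nabla W(q).
\end{equation}
Here $J$ is a bounded antisymmetric tridiagonal matrix with $Je_{-1}=-\sqrt{\kappa/M}\,e_0$. Define
$$
G(t):=(\kappa M)^{-1/2}(e_{-1},\ee^{tJ}e_0)\1_{\{t\ge0\}},\qquad c(t):=\kappa^{-1}(e_{-1},\ee^{tJ}e_{-1}).
$$

Let $T\ge1$ and $I:=[-T,T]$. Constants $C$ never depend on $T$. We identify a function such as $G$ with the operator $f\mapsto\int_IG(\cdot-s)f(s)\,\dd s$ on $\mathrm L^2(I)=\mathrm L^2(I,\R^d)$. On a probability space $(\Omega,\P)$, let $\zeta$ be a stationary centred Gaussian process whose $d$ components are independent with covariance $c$. Let $q$ solve the Volterra equation
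\begin{equation}\label{volterra}
q=\zeta-Gj\quad\text{on }I,\qquad j:=\nabla W(q),
\end{equation}
and put $w:=\ee^{-W(\zeta(-T))}/\E\,\ee^{-W(\zeta(-T))}$. The law of $w>0$ does not depend on $T$. With respect to the law of independent standard Gaussian coordinates $x_n$, the measure $\mu$ has a density proportional to $\ee^{-W(q)}$. Duhamel's formula for \eqref{xeq}, started at time $-T$, therefore shows:
\begin{equation}\label{law}
\text{under }w\P,\text{ the process }q\text{ has the law of }(q\circ\Phi_t)_{t\in I}\text{ under }\mu .
\end{equation}

We write $\hat f(\omega)=\int f(t)\ee^{-\ii\omega t}\dd t$ and define
$$
D(\omega):=\kappa-(M-\tfrac12)\omega^2+
\begin{cases}
\frac{\ii\omega}2\sqrt{4-\omega^2},&|\omega|\le2,\\[2pt]
-\frac{|\omega|}2\sqrt{\omega^2-4},&|\omega|\ge2.
\end{cases}
$$
Since $0<\kappa<4M-2$, this function has no real zero, and
\begin{equation}\label{sign}
\mathrm{Re}\,D(\omega)\le0\quad\text{for }|\omega|\ge\omega_1:=\big(\kappa/(M-\tfrac12)\big)^{1/2},\qquad \omega_1<2 .
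\end{equation}

\begin{lemma}\label{linear}
We have $\hat G=1/D$ and $|G(t)|\le C\br t^{-3/2}$. Moreover
$$
\hat c(\omega)=S(\omega):=\sqrt{4-\omega^2}\,|D(\omega)|^{-2}\,\1_{\{|\omega|<2\}}.
$$
\end{lemma}

\begin{proof}
For $t\ge0$, $G(t)$ is the position of the particle in the scalar system with $W=0$, started with $Mv=1$ and all other coordinates zero. Take Laplace transforms at $\mathrm{Re}\,z>0$. Square summability forces $\tilde y_n=\lambda^n\tilde v$, where $\lambda=(z-\sqrt{z^2+4})/2$ is the root of $\lambda^2-z\lambda-1$ in the unit disc. Hence $\tilde G(z)=(\kappa+Mz^2-z\lambda)^{-1}$, and letting $z\to\ii\omega$ gives $\hat G=1/D$.

This function is continuous, and smooth away from $\pm2$. Its first two derivatives are $O(\omega^{-2})$ at infinity. Near $\pm2$ they are $O(||\omega|-2|^{-1/2})$ and $O(||\omega|-2|^{-3/2})$. In the inversion formula, integrate by parts once, and once more at distance greater than $1/t$ from $\pm2$. This gives the bound on $G$.

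Finally, $c$ is even and $c'=-G$ on $(0,\infty)$, so $c(\infty)=1/\kappa-\hat G(0)=0$. It follows that $\hat c=-2\,\mathrm{Im}\,\hat G/\omega=S$.
\end{proof}

The motion before time $0$ acts on the later motion through
$$
h(t):=\1_{\{t\ge0\}}\int_{-T}^0G(t-s)j(s)\,\dd s .
$$
By \eqref{law} and (A), $\E(w|j(s)|^2)\le C$. So Lemma \ref{linear} bounds the $\mathrm L^2(w\P)$-norm of $h(t)$ by $C\br t^{-1/2}$, which just fails to be square integrable. The invariance of $\mu$ gives more.

\begin{lemma}\label{memory}
For every $\tau\ge1$ there are continuously differentiable processes $h_\nu$, $\nu\in\{-2,0,2\}$, such that for $t\in[\tau,2\tau]$ we have $h(t)=\sum_\nu\ee^{\ii\nu t}h_\nu(t)$ and
$$
\|h_\nu(t)\|_{\mathrm L^2(w\P)}\le C\tau^{-27/40},\qquad \|h_\nu'(t)\|_{\mathrm L^2(w\P)}\le C\tau^{-63/40}.
$$
\end{lemma}

\begin{proof}
For a bounded function $\theta$, the spectral theorem gives
$$
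G_\theta(t):=(\kappa M)^{-1/2}(e_{-1},\theta(-\ii J)\ee^{tJ}e_0)=-\frac1{2\pi}\int\ii\omega\,\theta(\omega)S(\omega)\ee^{\ii\omega t}\dd\omega .
$$
By \eqref{law} we may work with the stationary solution $x(t)$ of \eqref{xeq}. For a finitely supported sequence $f$,
$$
M^{-1/2}\int_{-T}^0(f,\ee^{-sJ}e_0)\,j(s)\,\dd s=(\ee^{-TJ}f,x(-T))-(f,x(0)).
$$
Under $\mu$ the coordinates $x_n$, $n\ge0$, are independent standard Gaussian vectors, and $x_{-1}$ is square integrable. So the right-hand side has $\mathrm L^2(\mu)$-norm at most $C\|f\|_2$. By continuity this bound on the left-hand side extends to all complex $f\in\ell^2$. Choosing $f$ so that $(f,\cdot)=\kappa^{-1/2}(e_{-1},\theta(-\ii J)\ee^{tJ}\,\cdot)$, we obtain
\begin{equation}\label{static}
\Big\|\int_{-T}^0G_\theta(t-s)j(s)\,\dd s\Big\|_{\mathrm L^2(w\P)}^2\le C\int|\theta|^2S\,\dd\omega .
\end{equation}

Let $\delta:=\tau^{-9/10}$. Fix a smooth function $\vartheta$ which equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. Put $\theta_{\pm2}(\omega):=\vartheta((\omega\mp2)/\delta)$, $\theta_0:=1-\theta_2-\theta_{-2}$ and
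$$
h_\nu(t):=\ee^{-\ii\nu t}\int_{-T}^0G_{\theta_\nu}(t-s)j(s)\,\dd s .
$$
Differentiation replaces $\theta_\nu$ by $\ii(\omega-\nu)\theta_\nu$. For $\nu=\pm2$, \eqref{static} yields the bounds $C\delta^{3/4}$ and $C\delta^{7/4}$, as claimed. The function $\theta_0S$ is smooth with compact support, and its $n$-th derivative is $O(\delta^{-n})$. Hence $|G_{\theta_0}(t)|+|G_{\theta_0}'(t)|\le C(\delta t)^{-30}$, whose integral over $[\tau,\infty)$ is at most $C\tau^{-2}$. This settles the case $\nu=0$.
\end{proof}

\section{A density for the trajectories}

Choose smooth even functions $\vartheta_1,\vartheta_2:\R\to[0,1]$ with compact support in $(-2,2)$, such that $\vartheta_1=1$ on $[-\omega_1,\omega_1]$ and $\vartheta_2=1$ on the support of $\vartheta_1$. From now on constants may depend on this choice. Define real functions $H,g,k$ by
$$
\hat H=(1-\vartheta_1)\hat G,\qquad \hat g=\vartheta_2\sqrt S,\qquad \hat k=\vartheta_1\hat G/\sqrt S .
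$$
Then $g$, $k$ and $G-H=g*k$ are Schwartz functions. By Lemma \ref{linear} and \eqref{sign},
\begin{equation}\label{H}
|H(t)|\le C\br t^{-3/2},\qquad \mathrm{Re}\,\hat H\le0 .
\end{equation}
Set
$$
(\Gamma\psi)(t):=\sum_ng(t-n)\psi_n,\qquad (Kf)_n:=\int_Ik(n-s)f(s)\,\dd s .
$$
A Schwartz function with spectrum in $[-4,4]$ has the same sum over $\Z$ as integral over $\R$, by Poisson summation. Therefore $\Gamma K=G-H$, and if $\phi$ has law $\gamma$, then $\Gamma\phi$ is stationary with spectral density $\vartheta_2^2S$. We may thus assume that
\begin{equation}\label{split}
\zeta=\xi+\Gamma\phi,
\end{equation}
where $\xi$ is a stationary Gaussian process with spectral density $(1-\vartheta_2^2)S$, independent of $\phi$.

Let $\1_-$ and $\1_+$ be the indicators of $(-\infty,0)$ and $[0,\infty)$. For two functions or sequences $f^1,f^2$ and a linear operator $F$, write
$$
f^{12}:=\1_-f^1+\1_+f^2,\qquad f^{21}:=\1_-f^2+\1_+f^1,\qquad F^\times:=\1_+F\1_--\1_-F\1_+ .
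$$
Then $(Ff)^{12}=F(f^{12})-F^\times(f^1-f^2)$. Let $\cB$ be the convex set of measurable symmetric matrix functions $B$ on $I$ with $-c_W\,\mathrm{Id}\le B\le0$. They act on $\mathrm L^2(I)$ by multiplication.

\begin{lemma}\label{inverse}
For $B\in\cB$ the operator $1+HB$ is invertible on $\mathrm L^2(I)$. Uniformly in $B\in\cB$, $t_0\in\R$ and $|b|\le3/4$,
$$
\|\br{\cdot-t_0}^b(1+HB)^{-1}f\|_2\le C\|\br{\cdot-t_0}^bf\|_2 .
$$
The same bound holds for the adjoint $(1+BH^*)^{-1}$.
\end{lemma}

\begin{proof}
Write $B=-V^2$ with $V$ symmetric. By \eqref{H} we have $(f,(1-VHV)f)\ge\|f\|_2^2$, so $1-VHV$ has an inverse of norm at most one. The identity
$$
(1+HB)^{-1}=1+HV(1-VHV)^{-1}V
$$
proves the case $b=0$.

For general $b$ put $\rho(t):=L+|t-t_0|$. By a Neumann series it suffices to show that $\rho^bH\rho^{-b}-H$ has norm at most $CL^{-1/2}$, and then to fix a large $L$. The kernel of this operator is $H(t-s)((\rho(t)/\rho(s))^b-1)$. Where $\rho(t)/\rho(s)\in[\frac12,2]$, it is bounded by $C\br{t-s}^{-3/2}\min(1,|t-s|/L)$, and Young's inequality applies. Elsewhere $|t-s|\ge\frac12\max(\rho(t),\rho(s))$, so the kernel is bounded by $C\rho(t)^{-3/4}\rho(s)^{-3/4}$, which has Hilbert--Schmidt norm at most $CL^{-1/2}$. The bound for the adjoint follows by duality.
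\end{proof}

\begin{lemma}\label{det}
The operators $G$ and $H$ are of trace class on $\mathrm L^2(I)$, and $\det(1+HB)>0$ for $B\in\cB$. Put $\Lambda(B):=\log\det(1+HB)$. For each $B\in\cB$ there is a matrix function $\rho_B$ with $|\rho_B|\le C$ such that, for all $B'\in\cB$,
\begin{equation}\label{det1}
\Big|\Lambda(B')-\Lambda(B)-\int_I\tr\big(\rho_B(B'-B)\big)\dd t\Big|\le C\|B'-B\|_2^2 .
\end{equation}
Moreover, for all $B^1,B^2\in\cB$,
\begin{equation}\label{det2}
|\Lambda(B^1)+\Lambda(B^2)-\Lambda(B^{12})-\Lambda(B^{21})|\le C .
\end{equation}
\end{lemma}

\begin{proof}
Since $\hat H$ is integrable, $H=H_1*H_2$ with $H_1,H_2\in\mathrm L^2(\R)$. So the operator $H$ is a product of two Hilbert--Schmidt operators, and the same holds for $G$. The determinant is real, it does not vanish on the convex set $\cB$, and it equals one at $B=0$. Hence it is positive.

Put $R_B:=(1+HB)^{-1}H=H-HB(1+HB)^{-1}H$. The first two derivatives of $\Lambda$ at $B$ are
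$$
V\mapsto\Tr(R_BV),\qquad (V,V')\mapsto-\Tr(R_BVR_BV').
$$
We have $R_B=H_1YH_2$ for an operator $Y$ on $\mathrm L^2(\R)$ with $\|Y\|\le C$. Thus $R_B$ has a continuous kernel bounded by $C$, and $\Tr(R_BV)=\int_I\tr(\rho_BV)\,\dd t$, where $\rho_B(t):=R_B(t,t)$. Also $\|R_BV\|_{\rm HS}\le C\|V\|_2$. Taylor's formula gives \eqref{det1}.

The expression in \eqref{det2} is the integral over $[0,1]^2$ of the mixed derivative of
$$
(s,s')\mapsto\Lambda\big(B^2+(s\1_-+s'\1_+)(B^1-B^2)\big).
$$
It is therefore bounded by $C\sup_B\|R_B^\times\|_{\rm HS}^2$. Now $F^\times$ is the commutator of $\1_+$ with $F$, and $\1_+$ commutes with $B$. Hence $R_B^\times=(1+HB)^{-1}H^\times(1+BH)^{-1}$. Both inverses are bounded by $C$, since $(1+BH)^{-1}=1-BR_B$. Finally $\|H^\times\|_{\rm HS}\le C$ by \eqref{H}.
\end{proof}

For $\psi\in E$ and a bounded Borel function $f$ on $I$, define the energy
$$
\cE(\psi,f):=\big(\psi,K\nabla W(f)\big)+\tfrac12\|K\nabla W(f)\|_2^2+\Lambda\big(D^2W(f)\big).
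$$
In the next proposition the path of $\xi$ is fixed, and we suppress it from the notation.

\begin{proposition}\label{density}
For every $\psi\in E$ and every bounded Borel function $m$ on $I$, the equation
\begin{equation}\label{stable}
f=\xi+\Gamma\psi+m-H\nabla W(f)
\end{equation}
has a unique bounded solution $f=Q(\psi,m)$, and
\begin{equation}\label{one}
\int\ee^{-\cE(\psi,Q(\psi,m))}\gamma(\dd\psi)=1 .
\end{equation}
If $q$ and $j$ are given by \eqref{volterra} and \eqref{split}, then $\psi:=\phi-Kj$ satisfies $q=Q(\psi,0)$. Given $\xi$, the sequence $\psi$ has the density $\ee^{-\cE(\psi,Q(\psi,0))}$ with respect to $\gamma$.
\end{proposition}

\begin{proof}
The maps $f\mapsto f+H\nabla W(f)$ and $f\mapsto f+G\nabla W(f)$ are continuously differentiable on the space of bounded Borel functions with the supremum norm. For fixed $T$ their derivatives have uniformly bounded inverses. For $G$ this is Gronwall's lemma. For $H$ it follows from Lemma \ref{inverse}, since $H$ maps $\mathrm L^2(I)$ to bounded functions. By Hadamard's global inverse function theorem, both maps are diffeomorphisms. In particular $Q$ is well defined, and $u(\psi):=K\nabla W(Q(\psi,m))$ is a continuously differentiable map from $E$ to $E^*$.

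Because $\Gamma K=G-H$, equation \eqref{stable} is equivalent to
$$
f=\xi+\Gamma\phi+m-G\nabla W(f),\qquad \phi=\psi+K\nabla W(f).
$$
So $\psi\mapsto\psi+u(\psi)$ is a diffeomorphism of $E$: to invert it, solve the first equation for $f$ and the second for $\psi$. The operators $\Gamma$ and $K$ are Hilbert--Schmidt between $\ell^2$ and $\mathrm L^2(I)$. With $B=D^2W(f)$ we therefore get
\begin{align*}
\det(1+Du)&=\det\big(1+KB(1+HB)^{-1}\Gamma\big)\\
&=\det\big(1+(G-H)B(1+HB)^{-1}\big)=\frac{\det(1+GB)}{\det(1+HB)} .
\end{align*}
The Volterra operator $GB$ has no nonzero eigenvalue, so the numerator equals one. All assertions now follow from Proposition \ref{kuo}.
\end{proof}

Fix $a:=1/40$ and put $\|f\|_a:=\|\br\cdot^af\|_2$. The variable $\Xi:=1+\sup_n\br n^{-2a}|\phi_n|$ has finite moments of all orders. Subtracting two instances of \eqref{stable} gives
\begin{equation}\label{diff}
Q(\psi,m)-Q(\psi,0)=(1+HB)^{-1}m\quad\text{for some }B\in\cB .
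\end{equation}
By Lemma \ref{inverse}, this difference has $\|\cdot\|_a$-norm at most $C\|m\|_a$.

The fact that the integral \eqref{one} does not depend on $m$ provides the cancellation we need.

\begin{lemma}\label{score}
Let $\psi=\phi-Kj$. There is a random function $r$ on $I$ with $|r(t)|\le C\Xi\br t^{2a}$ such that, simultaneously for all bounded $m$,
\begin{equation}\label{taylor}
\big|\cE(\psi,Q(\psi,m))-\cE(\psi,q)-(r,m)\big|\le C\Xi\|m\|_a^2 .
\end{equation}
For every deterministic bounded $m$,
\begin{equation}\label{fisher}
\E\big[(r,m)^2\big]\le C\|m\|_a^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $z:=Q(\psi,m)-q$ and $B:=D^2W(q)$. By (A),
$$
\nabla W(q+z)-j=Bz+e,\qquad |e|\le C|z|^2 .
$$
Hence $z=(1+HB)^{-1}(m-He)$. Put $\alpha(s):=\sum_nk(n-s)\phi_n$, so that $|\alpha(s)|\le C\Xi\br s^{2a}$. Expand the quadratic part of $\cE$, using $\psi+Kj=\phi$. Then apply \eqref{det1} together with $D^2W(q+z)-B=D^3W(q)z+O(|z|^2)$ and $|D^2W(q+z)-B|\le C|z|$. This gives
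$$
\cE(\psi,q+z)-\cE(\psi,q)=(\alpha,Bz+e)+(b,z)+O(\|z\|_2^2),
$$
where $b_l:=\tr(\rho_B\,\partial_lD^2W(q))$ is bounded by $C$. With $r:=(1+BH^*)^{-1}(B\alpha+b)$, the right-hand side equals
$$
(r,m)+(\alpha-H^*r,e)+O(\|z\|_2^2).
$$
By \eqref{H}, the Cauchy--Schwarz inequality and Lemma \ref{inverse},
$$
|H^*r(t)|\le C\|\br{\cdot-t}^{-3/4}r\|_2\le C\|\br{\cdot-t}^{-3/4}(B\alpha+b)\|_2\le C\Xi\br t^{2a}.
$$
This proves the bound on $r=B\alpha+b-BH^*r$. Since $\|z\|_a\le C\|m\|_a$, it also proves \eqref{taylor}.

Now let $m$ be deterministic with $\|m\|_a=1$. By \eqref{taylor} and Proposition \ref{density},
$$
\E\,\ee^{\mp(r,m)-C\Xi}\le\E\,\ee^{\cE(\psi,q)-\cE(\psi,Q(\psi,\pm m))}=1 .
$$
Thus $\P\{|(r,m)|>C\Xi+x\}\le2\ee^{-x}$ for $x\ge0$, and \eqref{fisher} follows.
\end{proof}

\section{Construction of the coupling}

Let $\xi,\phi^1,\phi^2$ be independent, where $\phi^1$ and $\phi^2$ have law $\gamma$. We denote the objects built from $(\xi,\phi^i)$ by $q^i,j^i,h^i,w^i,\psi^i,r^i,\Xi^i$. Note that the two copies share $\xi$. We exchange their labels on the right half-line and define
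$$
p^1:=Q(\psi^{12},0),\qquad p^2:=Q(\psi^{21},0).
$$

\begin{proposition}\label{coupling}
\begin{itemize}
\item[(i)] As $|t|\to\infty$, we have $\sup_{T\ge|t|}\E\min(1,|p^1(t)-q^{12}(t)|)\to0$.
\item[(ii)] For every $\varepsilon>0$ there is an $L$, independent of $T$, such that for every Borel set $\mathcal A$ of continuous paths on $I$,
$$
\P\{p^1\in\mathcal A\}\le\varepsilon+\ee^L\,\P\{q^1\in\mathcal A\}.
$$
\end{itemize}
\end{proposition}

\begin{proof}
We call a random variable {\em tight} if its laws for $T\ge1$ form a tight family. A variable which is bounded in $\mathrm L^2(w^i\P)$ is tight. Indeed, it is bounded in $\mathrm L^2(\P)$ on the event $\{w^i\ge\varepsilon\}$, whose probability does not depend on $T$ and tends to one as $\varepsilon\downarrow0$. In particular $\|h^i\|_a$ is tight, by Lemma \ref{memory}.

Write $[f]:=\int_I\br t^{-2}|f(t)|\,\dd t$ for functions and $[f]:=\sum\br n^{-2}|f_n|$ for sequences. Then $[j^i]$ and $[\psi^i]\le[\phi^i]+C[j^i]$ are tight. Each of the operators $F=\Gamma$, $K$, $K^*K$, $G-H$ has a kernel bounded by $C\br{t-s}^{-4}$. For $t$ and $s$ of opposite signs this is at most $C\br t^{-2}\br s^{-2}$, so
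\begin{equation}\label{local}
|(F^\times f)(t)|\le C\br t^{-2}[f].
\end{equation}

\medskip\noindent{\bf Step 1:} We show that exchanged solutions solve a perturbed equation. If $f^i=Q(\eta^i,0)$ for $i=1,2$, then the rule for $(Ff)^{12}$ gives
\begin{equation}\label{swap}
\begin{gathered}
f^{12}=Q(\eta^{12},m),\qquad f^{21}=Q(\eta^{21},-m),\\
m:=H^\times\big(\nabla W(f^1)-\nabla W(f^2)\big)-\Gamma^\times(\eta^1-\eta^2).
\end{gathered}
\end{equation}
First apply this to $q^1,q^2$, and call the resulting perturbation $\bar m$. Since $G^\times j^i=h^i$, \eqref{local} shows that $\bar m=h^1-h^2+\bar m_0$, where $\sup_t\br t^2|\bar m_0(t)|$ is tight. So $\|\bar m\|_a$ is tight. By \eqref{diff}, the norms $\|q^{12}-p^1\|_a$ and $\|q^{21}-p^2\|_a$ are tight as well.

Moreover, $z:=q^{12}-p^1$ satisfies $z=\bar m-HBz$ for some $B\in\cB$. Hence
$$
|z(t)|\le|h^1(t)|+|h^2(t)|+|\bar m_0(t)|+C\br t^{-a}\|z\|_a .
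$$
Together with Lemma \ref{memory}, this proves (i).

Next apply \eqref{swap} to $p^1,p^2$. A second exchange restores the original labels, so
$$
p^{12}=Q(\psi^1,m),\qquad p^{21}=Q(\psi^2,-m).
$$
We have $\nabla W(p^1)-\nabla W(p^2)=(\1_--\1_+)(j^1-j^2)+e$, where $\|e\|_2$ is tight by the above. Therefore
\begin{equation}\label{m}
m=h^1-h^2+m_0+H^\times e,\qquad\text{with }\sup_t\br t^2|m_0(t)|\text{ tight}.
\end{equation}
By \eqref{H}, the kernel of $H^\times$ satisfies
\begin{equation}\label{hs}
\iint\br t^{2a}|H^\times(t,s)|^2\,\dd t\,\dd s\le C .
\end{equation}
Hence $\|m\|_a$ is tight.

\medskip\noindent{\bf Step 2:} We show that $(r^i,m)$ is tight. Since $m$ is random, \eqref{fisher} does not apply directly, and we treat the terms of \eqref{m} one by one.

For $m_0$, and for the restrictions of $h^1$ and $h^2$ to $[0,1]$, the pointwise bound on $r^i$ suffices. Next, $|(r^i,H^\times e)|\le\|(H^\times)^*r^i\|_2\|e\|_2$. Applying \eqref{fisher} to $H^\times(\cdot,s)$ for each $s$ and using \eqref{hs}, we get $\E\|(H^\times)^*r^i\|_2^2\le C$.

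It remains to consider $h^l$, $l=1,2$, on the intervals $[\tau,\tau']$, where $\tau=1,2,4,\dots$ and $\tau'=\min(2\tau,T)$. Decompose $h^l$ as in Lemma \ref{memory}, and put
$$
\sigma_\nu(t):=\int_\tau^t\ee^{\ii\nu s}r^i(s)\,\dd s .
$$
By \eqref{fisher}, $\|\sigma_\nu(t)\|_{\mathrm L^2(\P)}\le C\tau^{1/2+a}=C\tau^{21/40}$. Integration by parts gives
$$
\int_\tau^{\tau'}r^i\cdot h^l\,\dd t=\sum_\nu\Big(\sigma_\nu(\tau')\cdot h^l_\nu(\tau')-\int_\tau^{\tau'}\sigma_\nu\cdot(h^l_\nu)'\,\dd t\Big).
$$
By the Cauchy--Schwarz inequality,
$$
\E\Big(\1_{\{w^l\ge\varepsilon\}}\Big|\int_\tau^{\tau'}r^i\cdot h^l\,\dd t\Big|\Big)\le C\varepsilon^{-1/2}\tau^{21/40}\big(\tau^{-27/40}+\tau^{-23/40}\big)\le C\varepsilon^{-1/2}\tau^{-1/20}.
$$
This is summable over dyadic $\tau$, which completes Step 2.

\medskip\noindent{\bf Step 3:} We show that the cost of the exchange,
$$
\Delta:=\cE(\psi^{12},p^1)+\cE(\psi^{21},p^2)-\cE(\psi^1,q^1)-\cE(\psi^2,q^2),
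$$
is tight. By \eqref{taylor} and Steps 1 and 2, the differences $\cE(\psi^1,p^{12})-\cE(\psi^1,q^1)$ and $\cE(\psi^2,p^{21})-\cE(\psi^2,q^2)$ are tight. It remains to bound
$$
\cE(\psi^{12},p^1)+\cE(\psi^{21},p^2)-\cE(\psi^1,p^{12})-\cE(\psi^2,p^{21}).
$$
The last two pairs of arguments arise from the first two by the exchange. So the determinants contribute at most $C$, by \eqref{det2}. The other terms of $\cE$ are bilinear forms with kernels $K$ and $\frac12K^*K$. For any bilinear form $b$,
\begin{align*}
&b(f^1,u^1)+b(f^2,u^2)-b(f^{12},u^{12})-b(f^{21},u^{21})\\
&\qquad=b\big(\1_-(f^1-f^2),\1_+(u^1-u^2)\big)+b\big(\1_+(f^1-f^2),\1_-(u^1-u^2)\big).
\end{align*}
By \eqref{local}, these terms contribute at most $C([\psi^1-\psi^2]+[\nabla W(p^1)-\nabla W(p^2)])^2$, which is tight.

\medskip\noindent{\bf Step 4:} Choose $L$ with $\P\{\Delta>L\}\le\varepsilon$ for all $T$. Condition on $\xi$, and let $\pi(\psi):=\ee^{-\cE(\psi,Q(\psi,0))}$. On $\{\Delta\le L\}$ we have $\pi(\psi^1)\pi(\psi^2)\le\ee^L\pi(\psi^{12})\pi(\psi^{21})$. The exchange preserves $\gamma\otimes\gamma$. By Proposition \ref{density}, therefore,
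\begin{align*}
\P\{p^1\in\mathcal A,\ \Delta\le L\,|\,\xi\}
&\le\ee^L\iint\1_{\mathcal A}(Q(\psi^{12},0))\,\pi(\psi^{12})\pi(\psi^{21})\,\gamma(\dd\psi^1)\gamma(\dd\psi^2)\\
&=\ee^L\,\P\{q^1\in\mathcal A\,|\,\xi\}.
\end{align*}
Taking expectations proves (ii).
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\cC$ be the set of functions on phase space of the form $f(q\circ\Phi_{s_1},\dots,q\circ\Phi_{s_n})$, with $f$ bounded and Lipschitz and all $s_i\ge0$. By \eqref{first}, the path of the particle determines $v,y_1,y_2,\dots$ by successive differentiation. So $\cC$ is dense in $\mathrm L^2(\mu)$. Write $A_t:=A\circ\Phi_t$. For $A\in\cC$ we also regard $A_t$ as a functional of the path of the particle.

It suffices to prove that $A_{-t}\to0$ weakly in $\mathrm L^2(\mu)$ as $t\to\infty$, whenever $A\in\cC$, $|A|\le1$ and $\int A\,\dd\mu=0$. Suppose that $A_{-t_n}\to X$ weakly along a sequence $t_n\to\infty$. Then $|X|\le1$, and we have to show that $X=0$.

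\medskip\noindent{\bf Step 1:} We make the shared noise $\xi$ negligible for the initial observation. For large $T$, the variable $Y:=w\,A_{-T}(q)$ is a fixed integrable functional of the path $\zeta(-T+\cdot)$, and $\E Y=0$ by \eqref{law}. Let $\eta>0$. We claim that $\vartheta_2$ can be chosen so that, for all such $T$,
\begin{equation}\label{eta}
\E\big|\E(Y\,|\,\xi)\big|\le\eta .
\end{equation}
Indeed, approximate $Y$ in $\mathrm L^1$ by a Lipschitz function $Y'$ of finitely many values of $\zeta(-T+\cdot)$. By \eqref{split}, $\E|\E(Y'|\xi)-\E Y'|$ is at most a constant depending only on $Y'$ times $(\int(1-\vartheta_2^2)S\,\dd\omega)^{1/2}$. This integral can be made arbitrarily small. We fix $\vartheta_2$ satisfying \eqref{eta}.

\medskip\noindent{\bf Step 2:} We show that $X$ takes nearly the same value on the two copies. Let $\varepsilon>0$, and choose $F\in\cC$ with $|F|\le1$ and $\|F-X\|_{\mathrm L^2(\mu)}\le\varepsilon$. Let $\ell>0$. By Mazur's lemma there is a finite convex combination $N$ of the functions $A_{\ell-t_n}$ which depends on the path only at times $\le-\ell$ and satisfies $\|N-X_\ell\|_{\mathrm L^2(\mu)}\le\varepsilon$. The function $F_\ell$ depends on the path only at times $\ge\ell$. Let $T$ be so large that all these times lie in $I$.

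By Proposition \ref{coupling}(i), we can fix $\ell$, depending only on $A$, $F$ and $\varepsilon$, such that
\begin{equation}\label{close}
\E|N(p^1)-N(q^1)|+\E|F_\ell(p^1)-F_\ell(q^2)|\le\varepsilon .
\end{equation}
Below, $o(1)$ denotes quantities which tend to zero with $\varepsilon$, uniformly in $F$, $\ell$, $N$ and $T$. By \eqref{law},
$$
\E\big(w^1|N(q^1)-F_\ell(q^1)|\big)\le2\varepsilon .
$$
Since $w^1>0$ has a fixed law and $|N-F_\ell|\le2$, this implies $\E|N(q^1)-F_\ell(q^1)|=o(1)$. Proposition \ref{coupling}(ii) then gives $\E|N(p^1)-F_\ell(p^1)|=o(1)$. Combining these two estimates with \eqref{close}, we obtain
$$
\E|F_\ell(q^1)-F_\ell(q^2)|=o(1).
$$

\medskip\noindent{\bf Step 3:} Let $Y^1:=w^1A_{-T}(q^1)$. Since $|Y^1|\le w^1$, and $w^1$ is integrable with a fixed law, Step 2 and \eqref{law} yield
$$
\int A_{-T}F_\ell\,\dd\mu=\E\big(Y^1F_\ell(q^1)\big)=\E\big(Y^1F_\ell(q^2)\big)+o(1).
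$$
The two copies are independent given $\xi$. By \eqref{eta}, the last expectation is therefore at most $\eta$ in absolute value. Take $T=t_n-\ell$ and let $n\to\infty$. The left-hand side equals $\int A_{-t_n}F\,\dd\mu$ and converges to $\int XF\,\dd\mu$. Letting $\varepsilon\downarrow0$, we find $\int X^2\,\dd\mu\le\eta$. As $\eta>0$ was arbitrary, $X=0$, and Theorem \ref{main} is proved. \hfill$\square$

\end{document}
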